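# Gibbs dynamics for the cubic fractional NLS on the circle below the half-wave threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $24/25\le\alpha<1$ we prove that the Galerkin approximations of the Wick-ordered defocusing cubic NLS on $\mathbb T$ with dispersion $|k|^\alpha$ converge for all times, almost surely with respect to the Gibbs measure. The limit is independent of the truncation and defines a measure-preserving flow. Such results were previously known for $\alpha>1$, a range that was expected to be optimal.

## 1. Introduction

Give $\mathbb T=\mathbb R/2\pi\mathbb Z$ its normalized measure and consider
$$i\partial_tu=|\partial_x|^\alpha u+{:}|u|^2u{:}.\tag{1}$$
Let $\mu$ be the law of $\sum_k g_k\lambda_k^{-1/2}e^{ikx}$, where $\lambda_k=1+|k|^\alpha$ and the $g_k$ are independent standard complex Gaussians. Its samples lie in $H^z$ exactly when $z<(\alpha-1)/2$. For $\alpha\le1$ they have infinite mass, so renormalization is needed.

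**Previous results.**

- Sun and Tzvetkov constructed a Gibbs-preserving flow for $\alpha>6/5$ [ST1], and then for $\alpha>(31-\sqrt{233})/14$ [ST2].
- Liang and Wang [LW] reached all $\alpha>1$, using the random averaging operators of Deng, Nahmod and Yue [DNY1]. They expected this range to be optimal, because the second Picard iterate has no smoothing at $\alpha=1$. The recent paper [WYZZ] treats $\mathbb T^2$ with $29/15<\alpha<2$.
- For $\alpha\le1$, to my knowledge, only weak solutions obtained by compactness were available: Burq, Thomann and Tzvetkov [BTT] for $\alpha=1$, and [ST1, Theorem 2] for $7/8<\alpha\le1$. These are subsequential limits on a new probability space. They were not known to be determined by their data or to form a flow.

A *cutoff* is an even, finitely supported Fourier multiplier $p:\mathbb Z\to[0,1]$ that is nonincreasing in $|k|$. An example is the projection $\Pi_n$ onto $|k|\le n$. Put
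$$q=p^2,\qquad \gamma_k=q(k)/\lambda_k,\qquad \nu_p=\sum_k\gamma_k,\qquad F_p(v)=(|v|^2-2\nu_p)v,$$
and let $v_p$ solve
$$i\partial_tv=|\partial_x|^\alpha v+qF_p(v)\tag{2}$$
with $v(0)=pu_0$. The truncated Gibbs measure is the probability measure
$$d\rho_p\propto e^{-U_p}d\mu,\qquad U_p(u)=\tfrac12\int\big(|pu|^4-4\nu_p|pu|^2+2\nu_p^2\big).$$
By Lemma 2, $\rho_{\Pi_n}$ converges in total variation to the Gibbs measure $\rho$, which is equivalent to $\mu$. Also, $F_{\Pi_n}(\Pi_nu)$ converges in $L^2(\mu;H^{-1})$, and this limit defines ${:}|u|^2u{:}$.

**Theorem 1.** *Let $24/25\le\alpha<1$.*

*(a) For $\rho$-almost every $u_0$, the whole sequence $v_{\Pi_n}$ converges to a limit $u$ in $C([-T,T];H^z)$, for all $T<\infty$ and $z<(\alpha-1)/2$. For any fixed sequence of cutoffs with $p_n=1$ on $|k|\le n$, the solutions $v_{p_n}$ converge almost surely to the same limit.*

*(b) Almost surely, $u$ solves (1) in distributions and $u(0)=u_0$.*

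*(c) There are a set $\Sigma$ of full measure and maps $\Phi_t:\Sigma\to\Sigma$ with $\Phi_0=\mathrm{Id}$ and $\Phi_t\Phi_{t'}=\Phi_{t+t'}$ for all real $t,t'$, such that $u=\Phi_\cdot u_0$ almost surely. Each $\Phi_t$ preserves $\rho$.*

The gauged truncation in [LW] differs from $v_{\Pi_n}$ by the phase $\exp(2it(\|\Pi_nu_0\|_2^2-\nu_{\Pi_n}))$, which converges almost surely. So the convergence and flow theorems of [LW] extend below $\alpha=1$, to data of infinite mass. As in [LW], uniqueness means uniqueness of the limit of the truncations. I do not claim that $24/25$ is optimal, and the case $\alpha=1$ is not covered.

**Method.** We join two cutoffs by a segment and differentiate along it. This reduces convergence to a bound for the linearized equation around a stationary solution.

Stationarity shows that frequency $K$ evolves almost linearly on times shorter than $K^{\alpha-1}$. This gives time-averaged bounds for the coefficients of the linearized equation (Section 3). One interaction does not average: a perturbation $w$ changes the low-frequency potential by $2\operatorname{Re}(\bar vw)$, and $v$ has unbounded mass. We treat this variation of the density as a second unknown. Local conservation of mass gives its equation a commutator structure (Section 4), and the enlarged system closes (Section 5).

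The use of invariance for a priori bounds follows [BB, BTT]. Frequency-dependent time intervals are used as in [KT], and Young integration in the interaction picture as in [CG].

## 2. Preliminaries

Fix $I=[-T,T]$ and
$$\kappa=1-\alpha\le0.04,\qquad\sigma=\kappa/2,\qquad\theta=0.46,\qquad s=0.026,\qquad\delta=0.035 .$$
Constants may depend on $\alpha$ and $T$, but never on the cutoff. Write $\omega(k)=|k|^\alpha$, $S(t)=e^{-it|\partial_x|^\alpha}$ and $\tilde v(t)=S(-t)v(t)$.

For dyadic $K\ge2$ let $\mathbb Z_K=\{K/2<|k|\le K\}$, and let $\mathbb Z_1=\{|k|\le1\}$. Let $\Delta_K$ be the projection onto $\mathbb Z_K$, and $P_K=\sum_{L\le K}\Delta_L$, with $P_{1/2}=0$. Every cutoff has the form $\sum a_n\Pi_n$ with $a_n\ge0$ and $\sum a_n\le1$.

**Lemma 2.** *Uniformly in $p$,*
$$\mathbb E_\mu\|\Delta_KF_p(pu)\|_2^2\lesssim K^{3\kappa},\qquad \|U_p-U_{p\Pi_n}\|_{L^2(\mu)}\lesssim n^{-(1-4\kappa)/2},$$
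*and $F_p(pu)-F_{p\Pi_n}(p\Pi_nu)\to0$ in $L^2(\mu;H^{-1})$. The functions $e^{-U_p}$ and $d\rho_p/d\mu$ are bounded in every $L^r(\mu)$, $r<\infty$.*

*Proof.* The double and triple convolutions of $\lambda_k^{-1}$ are $O(\langle k\rangle^{2\kappa-1})$ and $O(\langle k\rangle^{3\kappa-1})$. Wick's formula gives the first three claims.

For the last we use Nelson's argument. Since $U_{p\Pi_n}\ge-Cn^{2\kappa}$, hypercontractivity gives
$$\mu(U_p<-Cn^{2\kappa}-1)\lesssim\exp(-cn^{(1-4\kappa)/4}),$$
and $(1-4\kappa)/4>2\kappa$. Finally, $\mathbb E_\mu e^{-U_p}\ge1$ by Jensen's inequality. ∎

The equation $i\partial_tu=|\partial_x|^\alpha u+pF_p(pu)$ is a mass-conserving Hamiltonian ODE on the support of $p$, and is linear on the other modes. It therefore preserves $\rho_p$. Hence $v=v_p=pu$ is global, and is stationary under $\rho_p$.

We write $\mathcal X\prec b$ *at scale $K$* if $\|\mathcal X\|_{L^r}\le C_{r,\varepsilon}K^\varepsilon b$ for all $r<\infty$ and $\varepsilon>0$. The underlying measure is $\rho_p$. Estimates involving $v$ at a single time are proved under $\mu$, and are transferred by Lemma 2 and stationarity. We use three standard facts.

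**(P1)** Let $f$ be a polynomial of bounded degree in $(u,\bar u)$ that commutes with translations and has frequencies $O(K)$. Then $\|f\|_\infty\prec(\mathbb E_\mu\|f\|_2^2)^{1/2}$. Indeed, $\mathbb E_\mu|f(x)|^2$ is independent of $x$, so hypercontractivity and Bernstein's inequality apply.

**(P2)** A uniform bound $\prec b$ survives a supremum over $K^C$ values of a parameter. If $b\ge K^{-C}$, it also survives a supremum over finitely many bounded real parameters in which the derivatives are $\prec K^C$. For this, use a fine net and Morrey's inequality. By Lemma 2, this applies to the time dependence of polynomials in the modes $|k|\lesssim K$ of $v(t)$.

**(P3)** Let $H_{kk'}=\sum_{a,b}h_{kk'ab}\,g_a^\pm g_b^\pm$, where $g^+=g$, $g^-=\bar g$, and all indices are $O(K)$. Then $\|H-\mathbb EH\|_{\rm op}$ is $\prec$ the largest operator norm of the four *flattenings* of $h$:
$$(k\,|\,k'ab),\qquad(kab\,|\,k'),\qquad(ka\,|\,k'b),\qquad(kb\,|\,k'a).$$
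This is the random tensor estimate of [DNY2, Proposition 4.14], in the centered form of [K]. It follows by decoupling and two applications of the noncommutative Khintchine inequality.

Set
$$\|f\|_\flat=\sup_{\tau\in I}\sup_n\|S(\tau)\Pi_nf\|_\infty .$$
Cutoffs are contractions for this norm. For a Banach-valued function on $I$ and $\ell\le1$, set
$$[f]_\ell=\sup_{J\subset I,\ |J|\le\ell}|J|^{-2/3}\Big\|\int_Jf\,dt\Big\|,\qquad [f]=[f]_1,$$
where $J$ runs over intervals. Then $[f]\lesssim\ell^{-1/3}[f]_\ell$ and $[f]\le\sup\|f\|$.

Let $\|y\|_J$ be $\sup_J\|y\|$ plus $|J|^{2/3}$ times the $2/3$-Hölder seminorm of $y$ on $J$. For real-linear operators $\mathcal M(t)$, Young's inequality [Y] states that
$$\Big\|\int_J\mathcal M(t)y(t)\,dt\Big\|\lesssim[\mathcal M]_\ell\,|J|^{2/3}\|y\|_J\qquad(|J|\le\ell).\tag{3}$$

By (P1), (P2) and Lemma 2, at each time,
$$\|\Delta_K\tilde v\|_\flat\prec K^\sigma,\qquad\|\Delta_K\partial_t\tilde v\|_\flat\prec K^{\sigma+\kappa}.\tag{4}$$
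Thus increments of $\Delta_K\tilde v$ are $\prec K^\sigma\min(1,K^\kappa|t-t'|)$. By (P2), and by Kolmogorov's criterion with exponents slightly above $2/3$, we obtain in the norm $\|\cdot\|_\flat$
$$\sup_t\|\Delta_K\tilde v\|_\flat\prec K^\sigma,\qquad[\Delta_K\partial_t\tilde v]\prec K^{\sigma+2\kappa/3}.\tag{5}$$

## 3. Averaging along the nonlinear flow

For dyadic $R,L$ define the real functions
$$V_L(v)=|P_Lv|^2-|P_{L/2}v|^2-\sum_{k\in\mathbb Z_L}\gamma_k,\qquad\psi_L=\Pi_{L^\theta}V_L,$$
$$\psi_{R,R}=\Pi_{R^\theta}\sum_{L\le R}V_L,\qquad\psi_{R,L}=\psi_L\quad(L>R).$$

Given dyadic $R,K_1,\dots,K_4$, consider the frequencies $k_l\in\mathbb Z_{K_l}$ with $k_4=k_1-k_2+k_3$. The *far block* consists of those satisfying both inequalities
$$|k_1-k_2|>\max(R,K_1,K_2)^\theta,\qquad|k_3-k_2|>\max(R,K_2,K_3)^\theta.\tag{6}$$
The *near block* consists of those satisfying neither. For each block put
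$$\mathcal N(f_1,f_2,f_3)=\sum_{\rm block}\hat f_1(k_1)\overline{\hat f_2(k_2)}\hat f_3(k_3)e^{ik_4x}.$$
For every $R$, inclusion–exclusion gives
$$F_p(v)=2\sum_{L\ge R}\psi_{R,L}\,v+\sum_{\rm far}\mathcal N(v,v,v)-\sum_{\rm near}\mathcal N(v,v,v).\tag{7}$$

We use only blocks with $R=1$ or $K_4\le R\le8K_4$. Let $K=\max K_l$, let $E$ be the median of $K_1,K_2,K_3$, and put
$$G=K^{\theta-\kappa}\ \text{ if }K_4\le R,\qquad G=E^{\theta-\kappa}\ \text{ otherwise}.$$
Choose a position $j\in\{1,2,3\}$. Call the other two positions $a,b$, with $A=K_a\ge B=K_b$. Write $X=K_j$ and $Y=K_4$.

Representing the conditions (6) by Dirichlet kernels writes $\mathcal N$ as an integral of products of translates. Hence
$$\|\mathcal N(f_1,f_2,f_3)\|_2\lesssim\log^2(2K)\,\|\Delta_Af_a\|_\infty\|\Delta_Bf_b\|_\infty\|\Delta_Xf_j\|_2.\tag{8}$$
Let $\Omega=\omega(k_1)-\omega(k_2)+\omega(k_3)-\omega(k_4)$.

**Lemma 3.** *Let $\Lambda\ge1$, and consider the indicator of $\{|\Omega|\le\Lambda\}$ on a far block. Its four flattenings separating $k_j$ from $k_4$ have norms $\lesssim(AB\min(1,\Lambda/G))^{1/2}$.*

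*Proof.* Schur's test always gives $(AB)^{1/2}$. This suffices if $|\Omega|\gtrsim G$ throughout the block.

Call $l\in\{a,b\}$ *good* if, for each $l'\in\{j,4\}$, fixing the two frequencies other than $k_l,k_{l'}$ leaves $O(K_l\Lambda/G)$ choices of $k_l$. In each flattening, $k_l$ is grouped with $k_j$ or with $k_4$. So one good position suffices, by Schur's test.

When $k_l$ and $k_{l'}$ vary together, the derivative of $\Omega$ is $\pm(\omega'(k_l)-\omega'(k_{l'}))$. Since $\omega'(\xi)=\alpha\operatorname{sgn}(\xi)|\xi|^{-\kappa}$ and $\kappa>0$, its size is $\gtrsim K_l^{-1-\kappa}\min(|k_l-k_{l'}|,K_l)$. There are $O(1)$ intervals of monotonicity. Therefore, for $M\lesssim K_l$,
$$\#\{k_l:\ |k_l-k_{l'}|\ge M,\ |\Omega|\le\Lambda\}\lesssim\Lambda K_l^{1+\kappa}/M.\tag{9}$$
This is trivial when $K_l=1$.

*Case 1: $A\le K/16$.* Then $|k_j|,|k_4|\ge3K/8$ and $E=A$. By (9) with $M=A$, position $a$ is good provided $G\lesssim A^\alpha$. This holds if $K_4>R$. It also holds if $K_4\le R$ and $j\ne2$, since (6) then gives $A\gtrsim K^\theta$, and $\alpha\theta\ge\theta-\kappa$. If $j=2$, then $|\Omega|\gtrsim K^\alpha\ge G$.

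*Case 2: $A>K/16$, and $K_4\le R$, or $a=2$, or $E\ge c_0K$.* Here $c_0=c_0(\alpha)$ is a small constant. Both thresholds in (6) are $\gtrsim K^\theta$. Apply (9) to $l=a$ with $M=cK^\theta$. The inequality $|k_a-k_{l'}|<M$ is possible only for the pairs $\{1,3\}$ and $\{2,4\}$. For these pairs $k_a+k_{l'}$ is fixed, so they add only $O(M)$ values. As $\theta<1/2$, we have $M\lesssim K^{1+\kappa-\theta}$. So $a$ is good.

*Case 3: the remaining case.* By symmetry $a=3$. Then $E=\max(B,X)<c_0K$, $|k_3|\sim|k_4|\sim K$, and $G=E^{\theta-\kappa}$. If $B\ge E/16$, then (6) and (9) with $M=B^\theta$ show that $b$ is good. Otherwise $X=E$ and
$$|\Omega|\ge(E/2)^\alpha-(E/16)^\alpha-CEK^{-\kappa}\gtrsim E^\alpha,$$
provided $c_0$ is small. ∎

Let $\mathcal M(t)f$ be $S(-t)\mathcal N$ evaluated with $S(t)f$ in position $j$ and $v(t)$ in the other two positions. Let $\mathcal W(t)=S(-t)\mathcal N(v,v,v)$. We measure $\mathcal M$ in the $L^2$ operator norm and $\mathcal W$ in $\|\cdot\|_\flat$.

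**Proposition 4.** *At scale $K$,*
$$\sup_t\|\mathcal M\|\prec(AB)^\sigma,\qquad[\mathcal M]_{A^{-\kappa}}\prec(AB)^\sigma G^{-1/3},\tag{10}$$
$$\sup_t\|\mathcal W\|_\flat\prec(ABX)^\sigma,\qquad[\mathcal W]_{K^{-\kappa}}\prec(ABX)^\sigma G^{-1/3}.\tag{11}$$
*For far blocks with $R=1$, (10) also holds at scale $A$ for the supremum over all $X\ge16A$ and all $Y$.*

*Proof.* The first bound in each line follows from (8), (5), (P1) and (P2).

*Near blocks.* All four frequencies lie within $O(K^\theta)$ of each other. Split the input into frequency intervals of length $K^\theta$. For each interval, only a piece of $v$ on an interval of length $O(K^\theta)$ matters, and its $L^\infty$ norm is $\prec K^{(\theta-\alpha)/2}$. By (8) and almost orthogonality,
$$\sup_t\|\mathcal M\|\prec K^{\theta-\alpha}\sim(AB)^\sigma K^{\theta-1}.$$
This proves (10). Then (11) follows from (P1) and (P2).

*Far blocks.* Let $J=[t_0,t_0+h]$ with $h\le1$. Define $\mathcal M^0,\mathcal W^0$ by replacing $v(t)$ with $S(t-t_0)v(t_0)$. We have
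$$\Big|\int_Je^{-it\Omega}dt\Big|\lesssim h\sum_{m\ge0}2^{-m}\mathbf 1_{|\Omega|\le2^m/h}.$$
By (6), $\mathcal M^0$ has mean zero under $\mu$. So (P3) and Lemma 3 give
$$\Big\|\int_J\mathcal M^0\Big\|\prec(AB)^\sigma h\min\big(1,(hG)^{-1/2}\big).\tag{12}$$

The error $\mathcal M(t)-\mathcal M^0(t)$ is obtained by inserting $S(t-t')v(t')$ in place of $v(t)$, differentiating in $t'$, and integrating over $[t_0,t]$. The integrand depends only on $v(t')$. By (4) and (8), it is $\prec(AB)^\sigma A^\kappa$. Therefore
$$\Big\|\int_J\mathcal M\Big\|\prec(AB)^\sigma h\Big(\min\big(1,(hG)^{-1/2}\big)+hA^\kappa\Big).\tag{13}$$

Put $h_*=G^{-1/3}A^{-2\kappa/3}$. If $h\le\min(h_*,A^{-\kappa})$, the right side of (13) is $\lesssim(AB)^\sigma G^{-1/3}h^{2/3}$. If $h_*<h\le A^{-\kappa}$, split $J$ into intervals of length comparable to $h_*$. This gives
$$(AB)^\sigma hG^{-1/3}A^{\kappa/3}\le(AB)^\sigma G^{-1/3}h^{2/3}.$$
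The supremum over intervals with $h\ge K^{-3}$ is handled by (P2). Shorter intervals are handled by the bound on $\sup_t\|\mathcal M\|$. This proves (10).

For (11), note that $\int_J\mathcal W^0=(\int_J\mathcal M^0)\tilde v(t_0)$, so (12) bounds it in $L^2$ with an extra factor $X^\sigma$. The error integrand is $\prec(ABX)^\sigma K^\kappa$ in $L^2$. Both are polynomials in $v$ at a single time and commute with translations. By (P1) and (P2), the same bounds hold in $\|\cdot\|_\flat$. Conclude as before, with $K^\kappa$ in place of $A^\kappa$.

*Uniformity in $X$.* Here $G=A^{\theta-\kappa}$. The range $X\le16A^{4/\kappa}$ is already covered. For larger $X$, the conditions in (6) that involve $k_j$ hold automatically, so (8) holds with $\log(2A)$ in place of $\log(2K)$. It remains to prove (12) uniformly in $X,Y$ when $h\ge1/G$. In that range its right side is at least $1/A$.

If $j=2$, then $|\Omega|\gtrsim X^\alpha$. Summing absolute values over $k_a,k_b$ gives the bound $A^2X^{-\alpha}\le1/A$.

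If $j\ne2$, then $|\omega(k_j)-\omega(k_4)|\lesssim AX^{-\kappa}\le A^{-3}$. Dropping this difference from $\Omega$ costs $\prec1/A$. What remains is $\Delta_Yg\Delta_X$, where $g$ is a function independent of $X,Y$ and
$$\mathbb E_\mu\|g\|_2^2\lesssim(AB)^{-\alpha}\sum_{k_a,k_b}\min\big(h,|\omega(k_a)-\omega(k_b)|^{-1}\big)^2\lesssim(AB)^\kappa hA^{-\alpha}.$$
Now (P1) gives (12). The rest of the proof runs at scale $A$. ∎

## 4. Estimates for the density

Let $\varphi=\Pi_{R^\theta}\varphi$ be real with $\|\varphi\|_2\le1$, and let $|h|\le2T$. For real $\psi$, define the self-adjoint operators
$$Q=Q_h=S(-h)\big(P_R\varphi P_R-P_{R/2}\varphi P_{R/2}\big)S(h),\qquad\mathcal C(q,\psi)=i(\psi qQ-Qq\psi).$$
The matrix entries of $Q$ satisfy $|Q_{kl}|\le|\hat\varphi(k-l)|$, and vanish unless $\max(|k|,|l|)\in\mathbb Z_R$. So $Q$ involves only the dyadic shells between $R/8$ and $R$. Also,
$$\|Q_hf\|_2\le\|S(h)P_Rf\|_\infty+\|S(h)P_{R/2}f\|_\infty.\tag{14}$$

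**Proposition 5.** *Let $R\le L$. At scale $L$,*
$$\sup\|\psi_L\|_\infty\prec L^{-0.23},\tag{15}$$
$$\sup\|\mathcal C(\Pi_n,\psi_{R,L})v\|_2\prec L^{-0.08},\tag{16}$$
$$\sup|\langle\mathcal C(\Pi_n,\psi)v,v\rangle|\prec R^\kappa\min_{\sigma\le\beta\le1/2}(L^\theta/R)^\beta.\tag{17}$$
*The suprema are over $t,h,n,\varphi$, and in (17) also over real $\psi=\Pi_{L^\theta}\psi$ with $\|\psi\|_2\le1$.*

*Proof.* Only $n\le R$ matters, so by (P2) we may fix $t,h,n$.

Wick's formula gives $\mathbb E_\mu\|\psi_L\|_2^2\lesssim L^{\theta+1-2\alpha}$ and $\mathbb E_\mu\|\psi_{R,R}\|_2^2\lesssim R^{2\theta\kappa}$. By (P1) we obtain (15), and also $\|\psi_{R,R}\|_\infty\prec R^{\theta\kappa}$.

*Proof of (16).* If $L>R$, estimate the two terms of $\mathcal C$ separately, using (14), (15) and (P1). Each is $\prec L^{-0.23+\sigma}$.

Now let $L=R$, $\psi=\psi_{R,R}$ and $M=R^\theta$. Write $v=\sum v_J$ over frequency intervals $J$ of length $\lceil M\rceil$. Let $J^*$ be the $2M$-neighbourhood of $J$. The functions $\mathcal Cv_J$ have frequencies in $J^*$, so they are almost orthogonal. They vanish unless $J^*$ meets $\mathbb Z_R$.

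For such $J$, let $\Theta_1,\Theta_2$ be deterministic multipliers and $\varphi_J$ a translate of $\varphi$. Placing $\varphi_J$ in $L^2$ and using (P1), we get
$$\sup_\varphi\big(\|\psi\Theta_1\varphi_J\Theta_2v_J\|_2+\|\Theta_1\varphi_J\Theta_2(\psi v_J)\|_2\big)\prec M^\kappa(MR^{-\alpha})^{1/2}\sup_{J^*}|\Theta_1|\sup_{J^*}|\Theta_2|.\tag{18}$$

Call $J$ regular if $J^*\subset\mathbb Z_R$ and the symbol of $\Pi_n$ is constant on $J^*$. Only $O(1)$ contributing intervals are not regular. By (18), they give $R^{\theta\kappa+(\theta-\alpha)/2}\le R^{-0.23}$.

For regular $J$, $\mathcal Cv_J$ is either $0$ or $i[\psi,Q]v_J$. On $J^*$, the function $\omega$ is affine up to an error $O(M^2R^{-1-\kappa})$. Hence $Q$ acts on $v_J$ and $\psi v_J$ as $\bar\Theta\varphi_J\Theta$, where $|\Theta|=1$ and $|\Theta-1|\lesssim M^2R^{-1-\kappa}$ on $J^*$. Since $[\psi,\varphi_J]=0$, (18) applies with this gain. Summing squares over $O(R/M)$ intervals gives
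$$M^{2+\kappa}R^{-1-\kappa+\sigma}\le R^{2\theta-1}=R^{-0.08}.$$

*Proof of (17).* Put $M=L^\theta$. If $M\ge R/8$, the form is at most $2\|Qv\|_2\|\Pi_{R+M}v\|_\infty\prec R^\sigma M^\sigma$, as required.

If $M<R/8$, all the frequencies of $v$ involved are comparable to $R$. Write $\pi_k=\mathbf 1_{|k|\le n}$. The $\mu$-mean of the form is
$$i\sum_{k,l}\hat\psi(k-l)\,Q_{lk}\,(\gamma_k\pi_l-\gamma_l\pi_k).$$
Both $\gamma_k$ and $\pi_k$ are monotone in $|k|$. So for fixed $k-l=O(R^\theta)$, the absolute values of the last factor sum to $O(R^{\theta-\alpha})$. By Cauchy–Schwarz, the mean is $O(R^{\theta-\alpha})$.

The centered part is a random bilinear form in $(\hat\varphi,\hat\psi)$. Its tensor has entries $O(R^{-\alpha})$. The two matrix indices take $O(M)$ values, the two Gaussian indices take $O(R)$ values, and any three indices determine the fourth. Schur's test and (P3) give the bound
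$$R^{-\alpha}(MR)^{1/2}=R^\kappa(M/R)^{1/2},$$
which also dominates the mean. ∎

## 5. The linearized equation

List the estimates (5) and those of Propositions 4 and 5 as $\mathcal X_\iota\prec b_\iota$ at scale $K_\iota$. There are at most $CK^C$ of scale $K$. Fix $0<\varepsilon_0\le10^{-5}$ and put $f_\iota=\mathcal X_\iota/(b_\iota K_\iota^{\varepsilon_0})$. These are functionals of a solution of (2) on $I$, and
$$\|f_\iota\|_{L^r(\rho_p)}\lesssim_rK_\iota^{-\varepsilon_0/2}.\tag{19}$$

Let $p^\eta=(1-\eta)p^0+\eta p^1$ for $0\le\eta\le1$, where the cutoffs $p^0,p^1$ agree on $|k|\le N$. We allow $N=\infty$. Let $v=v^\eta$ be a $C^1$ family of solutions of (2) with cutoffs $p^\eta$. Assume that the cutoffs and solutions are supported in $|k|\le N_*$. Only scales $K_\iota\le2N_*$ will be needed. Let $Z=1+\max f_\iota(v^\eta)$, with the maximum taken over these scales.

Define
$$w=\partial_\eta v,\qquad\varrho_R(t,\tau)=\partial_\eta\big[\psi_R(S(\tau-t)v(t))\big]\quad(\tau\in I).$$
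The derivative acts on the constants $\gamma_k$ too. Put $y(t)=(\tilde w(t),(\varrho_R(t,\cdot))_R)$, with norm
$$\|y(t)\|=\|\tilde w(t)\|_*+\sup_{R,\tau}R^\delta\|\varrho_R(t,\tau)\|_2,\qquad\|f\|_*=\sup_KK^{-s}\|\Delta_Kf\|_2.$$

**Proposition 6.** *There is $c>0$ such that, deterministically,*
$$\|y\|_{C^{2/3}(I)}\le e^{CZ^3}\,\mathfrak e(\eta),\qquad\text{where }\ \mathfrak e(\eta)=\|y(0)\|+N^{-c}.$$

*Proof.* For an interval $J$ with $|J|\le1$, put $\mathcal Y=\|y\|_J+N^{-c}$. We show that the increment of $y$ over $J$ has norm at most
$$CZ^2|J|^{2/3}\mathcal Y.\tag{20}$$
Applied to subintervals, this gives $\|y\|_J\le2\inf_J\|y\|+N^{-c}$ when $|J|\ll Z^{-3}$. Iteration then proves the proposition.

Below we suppress the factor $Z^2$ and the losses $K_\iota^{\varepsilon_0}$. Each loss is absorbed by a strict inequality between exponents. The multiplier $q'=\partial_\eta q=2p^\eta p^1-2p^\eta p^0$ is supported in $|k|>N$ and is twice a difference of cutoffs. So (16) and (17) apply to both $q$ and $q'$.

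**Step 1: the equation for $w$.** We have
$$i\partial_t\tilde w=S(-t)\big(q\,\partial_\eta[F_p(v)]+q'F_p(v)\big).$$
Use (7) with $R=1$, so that $\psi_{1,L}=\psi_L$ and $\partial_\eta\psi_L=\varrho_L(t,t)$.

Multiplication by these functions shifts frequencies by at most $L^\theta$. Thus (5), (15) and $s>\sigma$ give
$$\|\psi_Lw\|_*+\|\varrho_L(t,t)v\|_*+\|q'(\psi_Lv)\|_*\lesssim L^{\theta s}(L^{-0.23}+L^{-\delta})\mathcal Y.$$
This is summable in $L$, since $\theta s<\delta$.

By (3), the block terms $q\mathcal M\tilde w$ require a bound on $\sum(X/Y)^s[\mathcal M]$, uniformly in $Y$. For far blocks with $X\ge16A$, we have $X\sim Y$. The last part of Proposition 4 gives
$$[\mathcal M]\lesssim A^{(5\kappa-\theta)/3}\le A^{-0.08},$$
which is summable in $A$ and $B$.

For all other blocks, $A\sim K$ and $B,X\lesssim E$. By (10),
$$(X/Y)^s[\mathcal M]\lesssim(X/Y)^s(AB)^\sigma\min\big(1,K^\kappa E^{\kappa-\theta}\big)^{1/3}.$$
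If $E\ge K/16$, this is $\lesssim K^{s+(5\kappa-\theta)/3}\le K^{-0.06}$. Otherwise $Y\sim K$. Replacing the power $1/3$ by $1/8$, we get
$$K^{\sigma-s+\kappa/8}E^{s+\sigma-(\theta-\kappa)/8}\le K^{-0.001}.$$
Both bounds are summable over blocks.

For the source terms $q'\mathcal W$, take $j$ to be the smallest input. By (11), $Y^{-s}[\mathcal W]$ obeys the last two bounds. Only $K>N$ contributes, so the sum is $O(N^{-c})$.

**Step 2: the equation for $\varrho_R$.** Fix $R$, $\tau$ and a test function $\varphi$ as in Section 4. Up to a time-independent constant,
$$\int\varphi\,\psi_R(S(\tau-t)v(t))=\langle Q_\tau\tilde v,\tilde v\rangle .$$
By (2) and (7), its time derivative is
$$2\sum_{L\ge R}\langle\mathcal C(q,\psi_{R,L})v,v\rangle+2\operatorname{Im}\sum_{\rm blocks}\pm\langle q\mathcal W,Q_\tau\tilde v\rangle.\tag{21}$$
Here $\mathcal C$ is built from $Q_{\tau-t}$, and only blocks with $K_4\le R\le8K_4$ occur. We differentiate (21) in $\eta$ and multiply by $R^\delta$.

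*The first sum.* If the derivative falls on $v$, then (16) gives $R^\delta L^{s-0.08}\mathcal Y$, because $\mathcal Cv$ has frequencies $O(L)$. This is summable over $L\ge R$, uniformly in $R$, since $s+\delta=0.061$.

If it falls on $q$, the term vanishes unless $R>N$. The same bound then holds, because $L^\sigma\le L^sN^{-c}$.

If it falls on $\psi_{R,L}$ with $L>R$, it produces $\varrho_L(t,t)$. By (17) with $\beta=\kappa+\delta$, the term is bounded by
$$R^{\delta+\kappa}(L^\theta/R)^{\kappa+\delta}L^{-\delta}\mathcal Y=L^{\theta(\kappa+\delta)-\delta}\mathcal Y\le L^{-0.0005}\mathcal Y,$$
which is summable in $L$.

If it falls on $\psi_{R,R}$, we use
$$\|\partial_\eta\psi_{R,R}\|_2\lesssim\|P_Rv\|_\infty\|P_Rw\|_2+R^\kappa\mathbf 1_{R>N}\lesssim R^{\sigma+s}\mathcal Y.$$
By (17) with $\beta=1/2$, the term is bounded by $R^{\delta+\sigma+s+\kappa-(1-\theta)/2}\mathcal Y\le R^{-0.14}\mathcal Y$.

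*The second sum.* Each block produces terms of three kinds:
$$\langle\mathcal M\tilde w,qQ_\tau\tilde v\rangle,\qquad\langle Q_\tau q\mathcal W,\tilde w\rangle,\qquad\langle\mathcal W,q'Q_\tau\tilde v\rangle.$$
By (5) and (14), the $L^2$-valued function $Q_\tau\tilde v$ satisfies $\|Q_\tau\tilde v\|_{J'}\lesssim K^\sigma$ whenever $|J'|\le K^{-\kappa}$.

For the first kind, apply (3) and (10) on such intervals $J'$. The functional $f\mapsto\langle\mathcal M(t)f,qQ_\tau\tilde v(t)\rangle$ then has
$$[\,\cdot\,]_{K^{-\kappa}}\lesssim K^{3\sigma}G^{-1/3},\qquad\text{hence}\qquad[\,\cdot\,]\lesssim K^{3\sigma+\kappa/3}G^{-1/3}.$$
Apply (3) again, now on $J$, using $\|\Delta_X\tilde w\|_J\le K^s\mathcal Y$.

For the second kind, (11) and (14) give the same bound for $[Q_\tau q\mathcal W]$ in $L^2$. We then pair with $P_R\tilde w$ by (3).

For the third kind, (3) and (11) give the same bound for $[\langle\mathcal W,q'Q_\tau\tilde v\rangle]$. This term vanishes unless $R>N$, and then $1\lesssim K^sN^{-c}$.

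Since $G=K^{\theta-\kappa}$, each block contributes at most $|J|^{2/3}\mathcal Y$ times
$$K^{\delta+s+3\sigma+(2\kappa-\theta)/3}\le K^{-0.005}.$$
This is summable over blocks. Taking the supremum over $\varphi,\tau,R$ proves (20). ∎

We cannot simply integrate Proposition 6 in $\eta$, because we have no moment bound for $e^{CZ^3}$. Instead we show that $Z$ barely changes along the segment.

Each $\mathcal X_\iota$ is a seminorm of a polynomial of degree at most three in the modes $|k|\lesssim K_\iota$ of $\tilde v$, their conjugates, and the constants $\gamma_k$ with $|k|\le K_\iota$. This seminorm is bounded by $CK_\iota^C$ times the $C^{2/3}(I)$ norms of the monomials. For the suprema over $X,Y$ in Proposition 4, this follows by summing absolute values over $k_a,k_b$. Also, $|\partial_\eta\gamma_k|\lesssim|k|/N$. Hence, for a fixed $C_1$ and almost every $\eta$,
$$|\partial_\eta f_\iota|\lesssim K_\iota^{C_1}Z^2\big(\|y\|_{C^{2/3}}+N^{-1}\big).\tag{22}$$

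Put
$$\Psi=1+\sum_{K_\iota\le2N_*}f_\iota^{\,r},\qquad\Xi=1+\sum_{K_\iota\le2N_*}K_\iota^{C_1}f_\iota^{\,r-1}.$$
By (19), we can fix $r$ so large that every $\rho_p$-moment of $\Psi(v_p)$ and $\Xi(v_p)$ is bounded uniformly in $p$. This remains true if the sums run over all scales.

**Lemma 7.** *Fix $c'>0$ and let $n$ be large. Suppose that*
$$\Psi(v^0)\le(\log n)^{1/4}+1,\qquad\int_0^1\Xi(v^\eta)\,\mathfrak e(\eta)\,d\eta\le n^{-c'}.$$
*Then $\Psi(v^\eta)\le\Psi(v^0)+1$ and $\|y\|_{C^{2/3}}\le n^{o(1)}\mathfrak e(\eta)$ for all $\eta$. In particular, $\sup_t\|v^1-v^0\|_*\le n^{-c'/2}$.*

*Proof.* Since $Z\le2\Psi$, Proposition 6 and (22) give $|\partial_\eta\Psi|\le e^{C\Psi^3}\,\Xi\,\mathfrak e$. As long as $\Psi\le\Psi(v^0)+1$, the exponential is $n^{o(1)}$, so $\Psi$ changes by at most $n^{-c'+o(1)}$. A continuity argument finishes the proof. ∎

## 6. Proof of Theorem 1

### Convergence

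Let $N$ be dyadic. Take $p^0=\Pi_N$, let $p^1$ be any cutoff equal to $1$ on $|k|\le N$, and let $v^\eta=v_{p^\eta}$.

We first bound the initial data. We have $\|w(0)\|_*\le\sum_{K>N}K^{-s}\|\Delta_Ku_0\|_2$. The function $\varrho_R(0,\tau)$ vanishes for $R\le N$. For $R>N$, it is the derivative of a quadratic polynomial in $\eta$ whose values obey the Gaussian estimate (15), with a supremum over $\tau$ by (P2). Thus, after decreasing $c$,
$$\|\mathfrak e(\eta)\|_{L^m(\mu)}\lesssim_mN^{-c}\qquad\text{for every }m.$$

Next we compare the measures. Let
$$\mathcal O_b=\{\sup_NU_{\Pi_N}\le b\},\qquad\mathcal E=\{\sup_\eta|U_{p^\eta}-U_{\Pi_N}|\le1\}.$$
Lemma 2 gives $\mu(\mathcal O_b)\to1$ as $b\to\infty$. Since $U_{p^\eta}$ is a quartic polynomial in $\eta$, Lemma 2 and hypercontractivity give $\mu(\mathcal E^c)\lesssim_mN^{-m}$ for every $m$.

On $\mathcal O_b\cap\mathcal E$ we have $d\mu\lesssim_bd\rho_{p^\eta}$ for all $\eta$. Hölder's, Minkowski's and Markov's inequalities now give, uniformly in $p^1$,
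$$\mu\Big(\mathcal O_b\cap\Big\{\int_0^1\Xi(v^\eta)\,\mathfrak e(\eta)\,d\eta>N^{-c/2}\Big\}\Big)\lesssim_{b,m}N^{-m}.\tag{23}$$
Similarly, with $\Psi$ summed over all scales,
$$\mu\big(\mathcal O_b\cap\{\Psi(v_{\Pi_N})>(\log N)^{1/4}\}\big)\lesssim_b(\log N)^{-2}.\tag{24}$$
The event in (24) does not depend on $p^1$, and the bound is summable over dyadic $N$.

Apply (23) to $p^1=\Pi_{2N}$ and to $p^1=p_n$ for $N\le n<2N$. By Borel–Cantelli and Lemma 7, almost surely, for all large $N$ and all these $p^1$,
$$\sup_t\|v_{p^1}-v_{\Pi_N}\|_*\le N^{-c/4},\qquad\sup_t\|\Delta_Kv_{p^1}\|_2\lesssim K^{\sigma+\varepsilon_0}\log N.\tag{25}$$
The second bound holds for $v_{\Pi_N}$ too. Given $z<-\sigma$, choose $\varepsilon_0<-z-\sigma$. Interpolating the two bounds gives a negative power of $N$ in $C(I;H^z)$. Summing over dyadic $N$ proves (a).

### Invariance and the equation

Under $\rho_{\Pi_N}$, the function $v_{\Pi_N}(t)$ has the law of $\Pi_Nu_0$. Since $\rho_{\Pi_N}\to\rho$ in total variation, $u(t)$ has law $\rho$ under $\rho$.

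By stationarity and Lemma 2,
$$\int_I\big\|F_{\Pi_N}(v_{\Pi_N})-F_{\Pi_n}(\Pi_nv_{\Pi_N})\big\|_{H^{-1}}dt$$
tends to zero in $L^1(\rho_{\Pi_N})$ as $n\to\infty$, uniformly in $N\ge n$. The same holds in $L^1(\rho)$ for the difference ${:}|u|^2u{:}-F_{\Pi_n}(\Pi_nu)$. For fixed $n$, part (a) gives $F_{\Pi_n}(\Pi_nv_{\Pi_N})\to F_{\Pi_n}(\Pi_nu)$. So the nonlinearities converge in probability in $L^1(I;H^{-1})$. This proves (b).

### The flow property

Let $\Phi^N_tx$ be the solution of (2) with cutoff $\Pi_N$ and datum $\Pi_Nx$. We claim that almost surely, along dyadic $N$,
$$\sup_{t,t_0\in I}\|\Phi_t^Nu(t_0)-u(t_0+t)\|_*\to0.\tag{26}$$
For the cutoff $\Pi_N$ and $N_*=N$, mass conservation gives the deterministic bound
$$\Xi(\Phi^N_\cdot x)\lesssim N^C(1+\|\Pi_Nx\|_2)^C.\tag{27}$$

Fix a large integer $m_0$ and put $N'=N^{m_0}$. Let $v^\eta$ be the family above with $p^1=\Pi_{N'}$, considered on $[-2T,2T]$. For $t_0$ in an $N^{-m_0}$-net of $I$, define a second family
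$$v^{\eta,t_0}(t)=\Phi_t^Nv^\eta(t_0),\qquad t\in I.$$
Its cutoff does not depend on $\eta$. We check the hypotheses of Lemma 7 for it.

- At $\eta=0$ it equals $v_{\Pi_N}(t_0+\cdot)$. So its $\Psi$ is at most that of $v_{\Pi_N}$ on $[-2T,2T]$.
- Its initial variation consists of $\Pi_Nw(t_0)$ and the functions $\varrho_R(t_0,t_0+\tau)$ with $R\le N$. By Lemma 7 for the first family, its norm is at most $N^{o(1)}\mathfrak e(\eta)$.
- Every moment of $\Xi(v^{\eta,t_0})$ under $\rho_{p^\eta}$ is bounded. By stationarity, these are the moments of $\Xi(\Phi^N_\cdot u_0)$. On $\mathcal E$ we have $d\rho_{p^\eta}\lesssim d\rho_{\Pi_N}$, and on $\mathcal E^c$ we use (27).

Thus (23) also holds with $\Xi(v^{\eta,t_0})$ in place of $\Xi(v^\eta)$. Take a union bound over the net and apply Lemma 7. Almost surely, for large $N$ and all net points $t_0$,
$$\sup_{t\in I}\|\Phi_t^Nv_{\Pi_{N'}}(t_0)-v_{\Pi_N}(t_0+t)\|_*\le N^{-c/8},\qquad\Psi(v^{1,t_0})\le(\log N)^{1/4}+1.$$

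Now let $t_0'\in I$ be arbitrary, and let $t_0$ be the nearest net point. By (25) and the Hölder bounds included in $\Psi(v_{\Pi_{N'}})$,
$$\|\Pi_N(u(t_0')-v_{\Pi_{N'}}(t_0))\|_2\lesssim N^{2-cm_0/4}.$$
Join these two data by a segment and evolve it by $\Phi^N$. The data have $L^2$ norm $O(N)$. By (27), this third family has $\Xi\,\mathfrak e\lesssim N^{C-cm_0/4}$, with $C$ independent of $m_0$. For large $m_0$, Lemma 7 applies once more. This proves (26).

Let $\Sigma_0$ be the set of $x\in H^{-1}$ for which $\Phi^N_tx$ converges in $H^{-1}$, locally uniformly in $t$, along dyadic $N$. Call the limit $\Phi_tx$, and put
$$\Sigma=\{x\in\Sigma_0:\ \Phi_{t'}x\in\Sigma_0\text{ and }\Phi_t\Phi_{t'}x=\Phi_{t+t'}x\text{ for all }t,t'\in\mathbb R\}.$$
By its definition, $\Sigma$ is invariant and the group law holds on it. By (26) for all integers $T$, it has full measure. We have already shown that each $\Phi_t$ preserves $\rho$. This proves (c). ∎
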